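\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\begin{document}

\title[Generic Simplicity for Hyperbolic Surfaces]{Generic Simplicity of the Spectrum for Closed Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every genus $g\ge2$, we show that the Laplacian on a generic closed hyperbolic surface has simple spectrum, so that the nonreal zeros of its Selberg zeta function are simple. For $g\ge4$, the nonzero eigenvalues are generically algebraically independent over $\Q$. To prove this, we continue the eigenvalue problem analytically in the length of a short closed geodesic, until the geodesic becomes a pair of cone points.
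\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that the multiple eigenvalues of a closed hyperbolic surface can be split without leaving the class of hyperbolic metrics. When the perturbations range over an infinite-dimensional space, splitting is well understood. Albert \cite{Al} and Uhlenbeck \cite{Uh} proved generic simplicity for eigenvalues, and Klopp and Zworski \cite{KZ} for Euclidean resonances. Borthwick and Perry \cite{BP} proved it for potential perturbations of asymptotically hyperbolic manifolds, and used it to identify resonances with scattering poles. These arguments test a first-order perturbation formula against all perturbations supported in an open set.

Much of the interest of these spectral data, however, comes from their relation to the Selberg zeta function, and that relation is lost when a potential is added. Hyperbolic metrics form a finite-dimensional family, in which the first-order formula gives only finitely many conditions. Hillairet and Judge \cite{HJ1} pointed out that no closed hyperbolic surface was known to have simple spectrum, and we know of no later example.

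Let $\mathcal T_g\cong\R^{6g-6}$ be the Teichm\"uller space of closed oriented hyperbolic surfaces of genus $g$. A property is \emph{generic} if it holds outside a meagre set of Lebesgue measure zero. For $X\in\mathcal T_g$, let
\[
0=\lambda_0(X)<\lambda_1(X)\le\lambda_2(X)\le\cdots
\]
be the eigenvalues of the Laplacian, repeated according to multiplicity. Our main result is:

\begin{theorem}\label{thm.simple}
For every $g\ge2$, all eigenvalues of a generic $X\in\mathcal T_g$ are simple.
\end{theorem}

In genus at least four, the eigenvalues satisfy no algebraic relation at all.

\begin{theorem}\label{thm.indep}
Let $g\ge4$. For generic $X\in\mathcal T_g$, the numbers $\lambda_j(X)$, $j\ge1$, are algebraically independent over $\Q$.
\end{theorem}

The nonreal zeros of the Selberg zeta function of $X$ are the points $\frac12\pm ir_j$ with $\lambda_j=\frac14+r_j^2>\frac14$, counted with multiplicity. Thus they are generically simple, and for $g\ge4$ their positive ordinates are generically linearly independent over $\Q$. These are the analogues of two classical conjectures on the Riemann zeta function.

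The theorems do not identify a particular surface with simple spectrum, and we do not decide whether Theorem \ref{thm.indep} holds for $g=2,3$. Nor do we treat resonances of infinite-area surfaces, since our bound on eigenvalue branches uses self-adjointness.

To prove Theorem \ref{thm.simple}, we shrink the length $\ell$ of a separating geodesic. Up to errors of size $e^{-c/\ell}$, the nonzero Fourier modes in the collar can be replaced by a boundary condition which is holomorphic in $\ell$ in a sector of opening greater than $\pi$. In such a sector, an identity which holds up to exponentially small errors holds exactly. It therefore holds at $\ell=i\alpha$, where the problem becomes that of two surfaces of lower genus, each with a cone point of angle $\alpha$. We show in this way that a persistent multiple eigenvalue yields, on the cone surfaces, equally many independent eigenfunctions vanishing at the cone points. We then open the angle to $2\pi$, where the cone point is an arbitrary point of a smooth surface, and use induction on the genus. Theorem \ref{thm.indep} follows from the monodromy of a scattering equation which governs the eigenvalues near $\frac14$.

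Eigenvalue branches under pinching were studied by Wolpert \cite{W1} and Judge \cite{J2}. Wolpert \cite{W2} used pinching, and Judge \cite{J1} used cone angles, to study cusp forms under multiplicity hypotheses. Following analytic branches into a degeneration is also the strategy of Hillairet and Judge for triangles \cite{HJ2,HJ3}. The substitution $\ell=i\alpha$, and the special role of $\alpha=2\pi$, are familiar from length identities and Weil--Petersson volumes \cite{TWZ,DN}. Our use of divergent expansions and monodromy is in the spirit of Bender and Wu \cite{BW}.

Section \ref{sec.families} introduces the families of surfaces, and section \ref{sec.branches} shows that eigenvalue branches stay bounded under pinching. In section \ref{sec.cont} we continue the eigenvalue problem to complex $\ell$, and in section \ref{sec.transfer} we transfer multiplicities to cone surfaces. Section \ref{sec.threshold} concerns the eigenvalues near $\frac14$. Both theorems are proved in section \ref{sec.proofs}.

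Throughout, $c$ and $C$ denote positive constants, and
\[
\kappa=\ell^2,\qquad L=2\log(1/\ell),\qquad \lambda=\tfrac14-\sigma^2 .
\]
A quantity is \emph{negligible} if it is $O(e^{-c/|\ell|})$ for some $c$.

\section{Analytic Families of Cone Surfaces}\label{sec.families}

By a \emph{cone surface} we mean a closed oriented surface $Z$ of constant curvature, possibly disconnected, with at most one cone point, of angle in $(0,2\pi]$, on each component. Its Laplacian is the Friedrichs extension. We call an eigenfunction \emph{cuspidal} if it has mean zero on all small circles about the cone points. At a point of angle $2\pi$ this says that the eigenfunction vanishes there. Let $m(Z)$ be the supremum, over all eigenvalues, of the dimension of the space of cuspidal eigenfunctions. If there are no cone points, $m(Z)=1$ means that the spectrum is simple.

A family $Z_t$ is \emph{analytic} if, locally in $t$, its members can be identified with a fixed surface so that the metric is an analytic function of $t$ with values in $L^\infty$. The identifications are to be bi-Lipschitz and to preserve polar coordinates near the cone points, the angular coordinate being measured as a fraction of the cone angle. Surfaces glued from polygons whose vertices, curvature and side pairings depend analytically on $t$ form such a family. Indeed, the identifications exist locally on the surface. They are patched by averaging with a partition of unity in the quadric model of the plane of constant curvature and renormalizing, an operation which is analytic and commutes with isometries.

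Over an interval, the eigenvalues of an analytic family can be arranged into analytic \emph{branches}, with locally analytic orthonormal eigenfunctions \cite[Chapter VII]{Ka}.

\begin{lemma}\label{lem.generic}
Let $Z_t$ be an analytic family over an interval or over $\R^N$. If one of the following properties holds for some $t_0$, then it holds outside a countable set in the first case, and generically in the second.
\begin{enumerate}
\item $m(Z_t)\le d$, for a given $d\ge0$.
\item A given polynomial vanishes at no tuple of eigenvalues of $Z_t$ with distinct positive indices.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an interval, and group together the branches which coincide identically. Different groups meet on a countable set. On the span of the eigenfunctions in one group, the map taking circular means is analytic in $t$, so its rank is maximal outside a discrete set. This proves the claim for (1). For (2), each of the countably many tuples of branches gives an analytic function which is nonzero at $t_0$.

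In $\R^N$, the exceptional set is a countable union of closed sets, as one sees by bounding the eigenvalues involved. It meets every line through $t_0$ in a countable set. Hence it is null, and therefore also meagre.
\end{proof}

Let $\gamma$ be an essential separating curve on a closed surface, and extend it to a pants decomposition. Fix all Fenchel--Nielsen coordinates except the length $\ell$ of $\gamma$, measuring twists as fractions of lengths. This defines a \emph{pinching family} $X_\ell$. For small $\ell$, the metric near $\gamma$ is
\begin{equation}\label{eq.metric}
V^{-1}da^2+V\,dx^2,\qquad V=a^2+\kappa,\quad |a|\le1,\quad x\in\R/\Z .
\end{equation}
For $\kappa=0$ this formula describes two cusps. For $\kappa=-\alpha^2$ and $|a|\ge\alpha$ it describes two cones of angle $\alpha$.

The rest of the surface continues in the same way. A pair of pants is the double of a region bounded by three geodesics, whose unit normals have inner products $-\cosh(\ell_j/2)$, where the $\ell_j$ are the boundary lengths. Since $\cosh(\ell/2)$ is entire in $\kappa$, the three geodesics and the Killing field $\partial_x$ are analytic in $\kappa$. Thus the complement of $\{|a|<1\}$ forms an analytic family for $\kappa$ near $0$, with identifications preserving $(a,x)$ near its boundary. For $\kappa=-\alpha^2$ we obtain a hyperbolic surface
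\[
Y_\alpha=Y^1_\alpha\sqcup Y^2_\alpha,\qquad 0\le\alpha<\pi,
\]
with one cone point of angle $\alpha$ on each component, or one cusp if $\alpha=0$. For $\alpha>0$ it is analytic in $\alpha$ and in the Fenchel--Nielsen coordinates. When the cone angles are less than $\pi$, every pants decomposition is realized by geodesics \cite{TWZ}. Hence every pair of hyperbolic cone surfaces of positive genus with a common angle $\alpha<\pi$ is the surface $Y_\alpha$ of some pinching family.

\begin{lemma}\label{lem.open}
The following hold for all but countably many $\alpha\in(0,\pi)$.
\begin{enumerate}
\item If some closed hyperbolic surface of genus $h$ has simple spectrum, there is a hyperbolic cone surface $Z$ of genus $h$ and angle $\alpha$ with $m(Z)=0$.
\item There are hyperbolic cone tori $Z^1,Z^2$ of angle $\alpha$ with $m(Z^1\sqcup Z^2)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a point $p$ at which no eigenfunction vanishes, and regard it as a cone point of angle $2\pi$. Then $m=0$. Take a geodesic triangulation with the single vertex $p$, for instance a Delaunay triangulation, and multiply all edge lengths by $t\ge1$, keeping the curvature $-1$. The cone angle tends to $0$ as $t\to\infty$, and Lemma \ref{lem.generic} applies.

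(2) Take two generic flat tori of area one, each with a marked point. Every nonzero eigenspace of their union is spanned by a sine and a cosine, so $m=1$. Each torus consists of two copies of a Euclidean triangle, with angles $\theta_j$. Replace this by the hyperbolic triangle with angles $t\theta_j$, $0<t<1$. We get cone tori of angle $2\pi t$ and area $2\pi(1-t)$. By the hyperbolic law of cosines, the squared side lengths are analytic in $t$ with simple zeros at $t=1$. After rescaling both tori to area one, the family is therefore analytic on $(0,1]$, and ends at the flat tori. The common rescaling does not change $m$, so Lemma \ref{lem.generic} applies again.
\end{proof}

\section{Eigenvalue Branches under Pinching}\label{sec.branches}

In the coordinate $y$ defined by $a=\ell\cot\ell y$, the metric \eqref{eq.metric} is $V(dx^2+dy^2)$. The coefficient $f$ of $e^{2\pi inx}$ in an eigenfunction satisfies
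\begin{equation}\label{eq.mode}
f_{yy}=(k^2-\lambda V)f,\qquad V=\frac{\ell^2}{\sin^2\ell y},\quad k=2\pi|n| .
\end{equation}

Since branches may cross, the minimax principle does not bound them. Results of the following kind are due to Wolpert \cite{W1} and Judge \cite{J2}; we give a proof for our family.

\begin{proposition}\label{prop.limit}
Every branch of $X_\ell$ has a finite limit as $\ell\to0$.
\end{proposition}

\begin{proof}
Let $u$ be the real normalized eigenfunction. The area form of \eqref{eq.metric} is $da\,dx$, so first-order perturbation theory gives
\begin{equation}\label{eq.HF}
\frac{d\lambda}{d\kappa}=\int_{|a|\le1}\bigl(u_a^2-V^{-2}u_x^2\bigr)\,da\,dx+O(\lambda).
\end{equation}
Put $J=\kappa\int_{|a|\le1}V^{-2}u_x^2$, $D=\lambda-J\ge0$ and $\eta=\kappa\lambda$. Then $d\eta/d\kappa\ge D-C\eta$, so $\eta$ has a finite limit $\eta_0\ge0$.

Suppose that $\eta_0>0$. With $t=a/\ell$ and $\omega=k/\ell$, we have $J=\sum J_n$ and $D\ge\sum D_n$, the sums being over $n\neq0$, where
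\[
J_n=\ell\int\frac{\omega^2|f|^2}{(1+t^2)^2}\,dt,\qquad
D_n=\ell\int\Bigl((1+t^2)|f_t|^2+\frac{\omega^2t^2|f|^2}{(1+t^2)^2}\Bigr)dt .
\]
The region $|t|\ge\delta$ contributes at most $\delta^{-2}D_n$ to $J_n$. With $\theta=\arctan t$, equation \eqref{eq.mode} reads
\[
f_{\theta\theta}+\omega^2\bigl(\epsilon+(1+\epsilon)t^2\bigr)f=0,\qquad \epsilon=\eta/k^2-1 .
\]
We use three estimates, valid for small $\ell$.

(a) If $k^2>\eta_0$, then $|f|^2$ is convex in $\theta$ on a fixed interval $|\theta|\le2\delta$. Its integral over $|\theta|\le\delta$ is then at most its integral over $\delta\le|\theta|\le2\delta$. Hence $J_n\le CD_n$, uniformly in $n$.

(b) For all $n$, the Poincar\'e inequality on $|t|\le2\omega^{-1/2}$ gives $J_n\le C\omega D_n$.

(c) If $\epsilon>0$, the energy $e=|f_\theta|^2+\omega^2(\epsilon+(1+\epsilon)t^2)|f|^2$ increases with $|t|$ on each side of $0$. Integrating over $1\le|t|\le2$ gives $e(\pm1)\le CD_n/\ell$. Therefore $\omega^2|f|^2\le CD_n/(\ell(\epsilon+t^2))$ for $|t|\le1$, and $J_n\le C\epsilon^{-1/2}D_n$.

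By (a) and (b), $\lambda\le CD/\ell$, so $D\ge c/\ell$. Thus $d\eta/d\kappa\ge D/2>0$ and $\eta>\eta_0$. Now (a) and (c) give $D\ge c\lambda\sqrt{\eta-\eta_0}$. It follows that $\sqrt{\eta-\eta_0}$ has derivative at least $c$ with respect to $\log\kappa$, which is impossible as $\log\kappa\to-\infty$. Hence $\kappa\lambda\to0$.

Finally, let $\chi(a)\ge0$ be a cutoff supported in $|a|<1$ and equal to $1$ for $|a|\le\frac12$. Multiplying \eqref{eq.mode} by $\chi\bar f/V$ gives
\[
\int\frac\chi V\bigl(|f_y|^2+k^2|f|^2\bigr)dy=\int\Bigl(\lambda\chi+\tfrac12(\chi/V)_{yy}\Bigr)|f|^2dy .
\]
Here $(\chi/V)_{yy}$ is bounded, because $(1/V)_{yy}=2\cos2\ell y$. Since $\sum_n k^2\int|f|^2dy\le\lambda$, we obtain $J/\kappa\le C\lambda(1+\lambda)$. By \eqref{eq.HF}, the function $(1+\lambda)^{-1}-C\kappa$ increases as $\kappa$ decreases. It is positive for small $\kappa$, since $\kappa\lambda\to0$. It therefore has a positive limit.
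\end{proof}

We will also need the mode $n=0$, which solves $(Vf_a)_a+\lambda f=0$. In the variable $a/\ell$ this equation is independent of $\ell$ and has a regular singular point at infinity. For bounded $\lambda$, its Cauchy data at the two ends of the collar are thus related by a matrix which, together with its inverse, is $O(\ell^{-C})$. For $\sigma\ne0$ and $|\Re\sigma|<1$, put
\[
\psi_\pm(a)=|a|^{-1/2\mp\sigma}\,{}_2F_1\bigl(\tfrac14\pm\tfrac\sigma2,\tfrac34\pm\tfrac\sigma2;1\pm\sigma;-\kappa/a^2\bigr),
\]
and write $f=p_i\psi_++q_i\psi_-$ on side $i=1,2$ of $\gamma$. Then
\begin{equation}\label{eq.neck}
p=\ell^{2\sigma}S(\sigma)q,\qquad
S(\sigma)=G(\sigma)\begin{pmatrix}-\csc\pi\sigma&1\\1&-\csc\pi\sigma\end{pmatrix},
\end{equation}
where $G(\sigma)=4^{-\sigma}\Gamma(\frac12+\sigma)^2/(\Gamma(\sigma)\Gamma(1+\sigma))$. Indeed, the hypergeometric connection formula, applied to the even and odd solutions, gives the eigenvalues of $S$ as
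\[
\frac{\Gamma(-\sigma)\,\Gamma(e+\sigma/2)^2}{\Gamma(\sigma)\,\Gamma(e-\sigma/2)^2},\qquad e=\tfrac14,\ \tfrac34 ,
\]
and these equal $G(\sigma)(\pm1-\csc\pi\sigma)$. In particular $S(\sigma)S(-\sigma)=I$, and $S$ is unitary on the imaginary axis.

\section{The Eigenvalue Problem and its Continuation in the Length}\label{sec.cont}

We first describe the functions of $\ell$ that will occur. Let $\mathcal A$ consist of the germs at $0$ of functions $f$ which are holomorphic in some sector
\[
0<|\ell|<\varepsilon,\qquad -\theta<\arg\ell<\pi+\theta,
\]
have a limit $f(0)$ at $0$, and have $f(\ell)-f(-\ell)$ negligible for $|\arg\ell|<\theta$. We write $\mathcal A(B)$ when the values lie in a Banach space $B$. Let $\F$ be the set of finite sums $\sum\ell^{r_j}f_j$ with $r_j\in\Q$ and $f_j\in\mathcal A$. The next lemma is a form of the theorems of Ramis--Sibuya and Watson; see \cite{Si}.

\begin{lemma}\label{lem.field}
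\begin{enumerate}
\item Every nonzero element of $\F$ is $c_0\ell^r(1+o(1))$, with $c_0\neq0$ and $r\in\Q$. In particular, an element which is negligible along a sequence of positive $\ell\to0$ is zero. Every $f\in\mathcal A(B)$ is $f(0)+O(\ell^2)$.
\item If $f\in\mathcal A(B)$, if $h_1,\dots,h_j\in\F$ are bounded, and if $\Psi$ is a scalar holomorphic function near the limit of $(f,h_1,\dots,h_j)$, then $\Psi(f,h_1,\dots,h_j)\in\F$.
\item $\F$ is an algebraically closed field.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $f\in\mathcal A(B)$ as a function of $\kappa$ on a disc slit along the ray $\arg\kappa=\theta$, or along $\arg\kappa=-\theta$. By Cauchy's formula, $f$ is the sum of a function holomorphic at $0$ and the Cauchy integral of its jump across the slit. The jump is $O(\exp(-c|\kappa|^{-1/2}))$. Expanding the Cauchy kernel, and using both slits, we get
\[
\Bigl\|f-\sum_{j<N}c_j\kappa^j\Bigr\|\le C^{N+1}(2N)!\,|\kappa|^N
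\]
in a slightly smaller sector. If all $c_j$ vanish, optimizing in $N$ shows that $f$ is negligible. Then $f=0$, because a nonzero bounded holomorphic function on a half-disc has $\log|f|$ locally integrable on the diameter. Thus a nonzero $f\in\mathcal A$ is $\kappa^jf_1$, with $f_1\in\mathcal A$ and $f_1(0)\ne0$. Grouping the exponents $r_j$ modulo $2$ proves (1).

The definition shows that the classes $\mathcal A(B)$ are closed under composition with holomorphic maps. In (2), the $h_i$ are polynomials in $t=\kappa^{1/N}$ over $\mathcal A$ for some $N$. So the composite is a holomorphic function of $t$ and of some $f_2\in\mathcal A(B')$. Sorting its Taylor series in $t$ writes it as $\sum_{j<N}t^j\Psi_j(\kappa,f_2)$, which proves (2).

We have shown that $\mathcal A$ is a discrete valuation ring with uniformizer $\kappa$ and residue field $\C$. It is Henselian by the holomorphic implicit function theorem. By the Newton--Puiseux theorem for such rings, the algebraic closure of its fraction field is obtained by adjoining the roots of $\kappa$. This is $\F$.
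\end{proof}

Now fix $\Lambda>1$, and choose $b>0$ with $\Lambda b$ sufficiently small. The circle $a=b$ is $y=y_0$, where $y_0=\ell^{-1}\arctan(\ell/b)$. Let $\Sigma$ be the sector $0<|\ell|<\varepsilon$, $-\pi/4<\arg\ell<5\pi/4$.

\begin{lemma}\label{lem.jost}
For real $k\ge2\pi$, $\ell\in\Sigma\cup\{0\}$ and $|\lambda|\le\Lambda$, there is a solution $f_k$ of \eqref{eq.mode} such that $N_k(\ell,\lambda)=-f_k'(y_0)/f_k(y_0)$ has the following properties, with constants independent of $k$.
\begin{enumerate}
\item $N_k$ is holomorphic for $\ell\in\Sigma$, is continuous at $\ell=0$, and satisfies $|N_k-k|\le1$. The difference $N_k(\ell,\lambda)-N_k(-\ell,\lambda)$ is negligible for $|\arg\ell|<\pi/4$.
\item If $\ell=i\alpha$ with $\alpha\ge0$, then $f_k\sim e^{-ky}$ as $y\to+\infty$.
\item If $\ell>0$ and $\lambda$ is real, every solution $v$ of \eqref{eq.mode} satisfies
\[
|v'(y_0)+N_kv(y_0)|\le Ce^{-c/\ell}\bigl(|v(y_0)|+|v(\pi/\ell-y_0)|\bigr).
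\]
\item If $\ell>0$ and $\lambda>0$, then $\Im N_k$ is nonzero, with sign independent of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_1=1/(2|\ell|)$, and consider the rays of direction $\frac12(\frac\pi2-\arg\ell)$ issuing from a small neighborhood of the segment $[y_0,y_1]$. They make an angle less than $3\pi/8$ with the positive axis. On them, $\ell y$ stays within distance $1$ of a ray from the origin with argument in $(\pi/8,7\pi/8)$. Hence $|V|\le C|y|^{-2}$, and the integral of $|V|$ along each ray is $O(b)$. Set $f_k=e^{-ky}h$, where
\[
h(y)=1-\lambda\int_y^\infty\frac{1-e^{-2k(y'-y)}}{2k}\,V(y')h(y')\,dy'
\]
and the integral is taken along the ray. Iteration gives a solution with $h-1$ and $h'$ of size $O(\Lambda b)$. By Cauchy's theorem it is unchanged by small rotations of the rays, so it is holomorphic in $\ell$. It converges as $\ell\to0$ by dominated convergence. This proves (2) and the first sentence of (1).

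The solutions for $\ell$ and $-\ell$ satisfy the same equation. Evaluating their Wronskian at $y_0$ and at $y_1$ completes the proof of (1). For (3), note that $\lambda V<k^2$ on $[y_0,\pi/\ell-y_0]$. So $|v|$ is largest at an endpoint, and $|v'(y_1)|\le Ck\max|v|$. Now evaluate the Wronskian of $v$ and $f_k$ at $y_0$ and at $y_1$.

For (4), observe that in the upper half-plane $V$ is a holomorphic function of $e^{2i\ell y}$ vanishing at $0$. Hence $f_k$ is the Frobenius solution $e^{-ky}(1+O(e^{2i\ell y}))$. If $N_k$ were real, $f_k(y)$ and $\overline{f_k(\bar y)}$ would be proportional. On the line $y=(\pi/2+it)/\ell$, the equation becomes
\[
-f_{tt}+\lambda\sech^2(t)f=\omega^2f,\qquad\omega=k/\ell .
\]
The two solutions are asymptotic to multiples of $e^{-i\omega t}$ at $+\infty$ and at $-\infty$ respectively, so this barrier would be reflectionless. But its reflection and transmission amplitudes have ratio of modulus $|\cos\pi\sigma|/\sinh\pi\omega$ \cite[\S25]{LL}, which is nonzero for $\lambda>0$. The sign of $\Im N_k$ is constant by continuity in $k$.
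\end{proof}

Let $K=K^1\sqcup K^2$ be the complement of $\{|a|<b\}$, with its metric extended holomorphically to small complex $\kappa$. For $u\in H^1(K)$, let $u^i_n$ be the Fourier coefficients of $u$ on $\partial K^i$. For $w=(u,\xi)\in H^1(K)\oplus\C^2$, define $A(\ell,\lambda)w\in H^1(K)^*$ by
\[
\langle Aw,v\rangle=\int_K(\nabla u\cdot\nabla v-\lambda uv)
+\sum_{i=1}^2\Bigl(\sum_{n\ne0}N_{2\pi|n|}u^i_nv^i_{-n}-\xi_iv^i_0\Bigr),
\]
with no complex conjugation. The equation $Aw=0$ says that $u$ solves the eigenvalue equation on $K$, that its nonzero modes match the $f_k$, and that $\xi_i$ is the outward $y$-derivative of its zero mode on $\partial K^i$. We write $z^i(w)=(u^i_0,\xi_i)$ for the Cauchy data of the zero mode, and $z=(z^1,z^2)$.

The operator $A=A^1\oplus A^2$ is a sum of two Fredholm operators of index one. By Lemma \ref{lem.jost}(1), it belongs to $\mathcal A(B)$, where $B$ is the space of bounded holomorphic operator functions on $|\lambda|<\Lambda$. (Convergence in norm at $\ell=0$ holds because $N_k-k$ is bounded and traces lie in $H^{1/2}$.) We record three facts.

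\begin{enumerate}
\item[(A1)] An eigenfunction of $X_\ell$ with eigenvalue $\lambda<\Lambda$ restricts to a vector $w\ne0$ with $\|Aw\|\le Ce^{-c/\ell}\|w\|$. This follows from Lemma \ref{lem.jost}(3) and unique continuation.
\item[(A2)] If $\ell=i\alpha$, a nonzero solution of $Aw=0$, $z(w)=0$ extends by the $f_k$ to a cuspidal eigenfunction of $Y_\alpha$. If $\ell=0$, it extends to a cusp form on $Y_0$.
\item[(A3)] By the symmetry of the form, $\det(z^i(w),z^i(w'))=\langle A^iw,u'\rangle-\langle A^iw',u\rangle$.
\end{enumerate}

Fix $\lambda_*\in[0,\Lambda)$. Lyapunov--Schmidt reduction of each $A^i$ at $(0,\lambda_*)$ gives a matrix $M=M^1\oplus M^2$ with $D$ columns and an injection $R:\C^D\to H^1(K)\oplus\C^2$, both holomorphic functions of $A$. They satisfy $\ker A=R\ker M$, and every $w$ can be written
\begin{equation}\label{eq.reduce}
w=Rv+O(\|Aw\|),\qquad Mv=O(\|Aw\|).
\end{equation}
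Let $\widehat M$ be $M$ with the four rows $zR$ appended. Its kernel represents the solutions of $Aw=0$, $z(w)=0$. For $\ell=0$ and $\lambda<0$ there are no such solutions, by positivity. By analytic Fredholm theory they exist at $\ell=0$ only for a discrete set of $\lambda$. Thus some $D\times D$ minor of $\widehat M(0,\lambda)$ is not identically zero.

\section{Multiple Eigenvalues and Cone Points}\label{sec.transfer}

A multiple eigenvalue always has an eigenfunction whose zero mode in the collar is negligible. This places the eigenvalue, up to a negligible error, in $\F$.

\begin{lemma}\label{lem.root}
Suppose that $X_\ell$ has a multiple eigenvalue $\lambda(\ell)\to\lambda_*$ for a sequence $\ell\to0$. Then there is a nonconstant $\tilde\lambda\in\F$ such that $\lambda-\tilde\lambda$ is negligible along a subsequence, and $\widehat M(\ell,\tilde\lambda(\ell))$ has nontrivial kernel for all small $\ell$ with $0\le\arg\ell\le\pi$. If $\lambda(\ell)$ is a multiple eigenvalue depending continuously on all small $\ell>0$, then $\lambda-\tilde\lambda$ is negligible for all these $\ell$.
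\end{lemma}

\begin{proof}
Restrict a two-dimensional space of eigenfunctions to $K$. By (A1) and (A3), the map $z^1$ has negligible determinant in an orthonormal basis of the resulting plane. So the plane contains a unit vector $w$ with $z^1(w)$ negligible. The Cauchy data at the two ends of the collar are related by a matrix of size $O(\ell^{-C})$, so $z^2(w)$ is negligible too. By \eqref{eq.reduce}, all $D\times D$ minors of $\widehat M(\ell,\lambda(\ell))$ are negligible.

Choose one which is not identically zero at $\ell=0$. Near $\lambda_*$ it is a unit times a Weierstrass polynomial in $\lambda$. The coefficients depend holomorphically on the minor, so they lie in $\mathcal A$, and the roots lie in $\F$. Thus $\lambda(\ell)$ is at negligible distance from a root. Along a subsequence this is a fixed root $\tilde\lambda$. In the continuous case it is always the same root, since distinct roots are at least $\ell^C$ apart. The $D\times D$ minors of $\widehat M(\ell,\tilde\lambda(\ell))$ belong to $\F$ and are negligible along a sequence, so they vanish.

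Suppose that $\tilde\lambda$ is the constant $\lambda_*$. For small $\ell>0$ there is then $w\ne0$ with $A(\ell,\lambda_*)w=0$ and $z(w)=0$, so
\[
\int_K\bigl(|\nabla u|^2-\lambda_*|u|^2\bigr)+\sum_i\sum_{n\ne0}N_{2\pi|n|}|u^i_n|^2=0 .
\]
If $\lambda_*=0$, take the real part. If $\lambda_*>0$, take the imaginary part and use Lemma \ref{lem.jost}(4). In both cases all $u^i_n$ vanish. Then $u$ has zero Cauchy data on $\partial K$, so $w=0$, a contradiction.
\end{proof}

To retain the full multiplicity, we must show that the zero mode is negligible on the whole eigenspace. The reason will be that the factor $\ell^{2\sigma}$ in \eqref{eq.neck} is transcendental over $\F$.

\begin{theorem}\label{thm.transfer}
If $d\ge2$ branches of a pinching family coincide identically, then $m(Y_\alpha)\ge d$ for all small $\alpha>0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop.limit}, the common branch $\lambda(\ell)$ has a limit $\lambda_*$. Take $\Lambda>\lambda_*$, and let $\tilde\lambda$ be given by Lemma \ref{lem.root}. Write $\tilde\lambda=\frac14-\sigma^2$ with $\sigma\in\F$, and put $\tau=\ell^{2\sigma}$. Note that $|\Re\sigma|<\frac34$ for small $\ell$. Since $\sigma$ is nonconstant, $G(\sigma)$, $\csc\pi\sigma$ and $\cot\pi\sigma$ are nonzero elements of $\F$. Also, the passage from $z^i$ to the coefficients $(p_i,q_i)$ in \eqref{eq.neck} is an invertible matrix over $\F$.

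By (A3), the pairs $(p_i,q_i)$ coming from the kernel of $M^i(\ell,\tilde\lambda)$ over $\F$ lie on a line in $\F^2$. Let $(P_i,Q_i)\ne0$ span such a line. The nonzero singular values of a matrix over $\F$ are at least $\ell^C$. Hence, by (A1) and \eqref{eq.reduce}, an eigenfunction of $X_\ell$ with eigenvalue $\lambda(\ell)$ and $\|w\|=1$ has
\[
(p_i,q_i)=t_i(P_i,Q_i)+O(e^{-c/\ell})
\]
for some numbers $t_i$. By \eqref{eq.neck}, the vector $(\diag P-\tau S(\sigma)\diag Q)\,t$ is negligible. Here replacing $\lambda$ by $\tilde\lambda$ causes only negligible errors, since the coefficients and their $\lambda$-derivatives are $O(\ell^{-C})$. The determinant of this matrix is
\[
\Phi=P_1P_2+\tau\,G\csc(\pi\sigma)\,(P_1Q_2+P_2Q_1)+\tau^2G^2\cot^2(\pi\sigma)\,Q_1Q_2,
\]
a nonzero polynomial in $\tau$ over $\F$.

We claim that $\Phi$ is not $O(\ell^\infty)$ as $\ell\to0^+$. Otherwise, factoring it over $\F$ and using continuity, we would have $\tau=\rho+O(\ell^\infty)$ for a fixed root $\rho\in\F$. Since $|\tau|\ge\ell^2$, the root is nonzero, so $\rho=\ell^re^{h}$ with $r\in\Q$ and $h\in\F$ bounded. Taking logarithms, and adjusting $h$ by a constant, gives
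\[
(2\sigma-r)\log\ell=h+O(\ell^\infty).
\]
As $2\sigma-r\ne0$, this makes $\log\ell$ equal to an element of $\F$ up to $o(1)$. That contradicts Lemma \ref{lem.field}(1).

Thus $|\Phi|\ge\ell^C$ along a sequence $\ell\to0$. Along it, $t$ and hence $z(w)$ are negligible, uniformly over the eigenspace. So $\widehat M(\ell,\tilde\lambda(\ell))$ is negligible on a subspace of dimension $d$, and its minors of order $D-d+1$ are negligible along the sequence. They belong to $\F$, so they vanish. Now put $\ell=i\alpha$ and use (A2).
\end{proof}

When the cone surfaces have no cuspidal eigenfunctions, every branch descends to the bottom of the spectrum.

\begin{proposition}\label{prop.descend}
Suppose that $m(Y_\alpha)=0$ for arbitrarily small $\alpha>0$. Then for small $\ell$ each branch is a simple eigenvalue $\lambda_j(X_\ell)$ with fixed index $j$, and its limit lies in $[0,\frac14]$. If the limit is less than $\frac14$, the convergence has rate $O(\ell^c)$.
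\end{proposition}

\begin{proof}
By Proposition \ref{prop.limit}, Lemma \ref{lem.root} and (A2), the branch is simple for small $\ell$, so its index is eventually constant. With $a=\ell\sinh\rho$ and $v=V^{1/4}f$, the equation of the zero mode becomes
\begin{equation}\label{eq.liouville}
-v_{\rho\rho}+\tfrac14(1+\sech^2\rho)\,v=\lambda v
\end{equation}
on an interval of length $L+O(1)$. Disjointly supported test functions therefore give $\limsup\lambda_j(X_\ell)\le\frac14$ for every $j$.

Equation \eqref{eq.liouville} also shows that $\int|\nabla F|^2\ge\frac14\int|F|^2$ for $F$ supported in the collar. If the limit is less than $\frac14$, apply this to $F=\chi V^{-c/2}u$ with $c$ small. This gives the Agmon estimate $\int_{|a|\le1} V^{-c}(u^2+|\nabla u|^2)\le C$. By \eqref{eq.HF},
\[
|d\lambda/d\kappa|\le C+\int_{|a|\le1}V^{-1}|\nabla u|^2\le C\kappa^{c-1}. \qedhere
\]
\end{proof}

\section{Scattering Theory near the Threshold}\label{sec.threshold}

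The Eisenstein series of the cusped surface $Y_0^i$ has zero mode $y^{1/2+\sigma}+\varphi_i(\sigma)y^{1/2-\sigma}$, where $y=1/|a|$. We recall the standard properties of $\varphi_i$ \cite{Se,Iw}. It is meromorphic on $\C$, satisfies $\varphi_i(\sigma)\varphi_i(-\sigma)=1$, and has modulus one on the imaginary axis. In $\Re\sigma\ge0$ it has finitely many poles, and it is bounded away from them. These poles are simple, lie in $(0,\frac12]$, and have positive residues. For $\Re\sigma>\frac12$,
\begin{equation}\label{eq.dirichlet}
\varphi_i(\sigma)=\frac{\sqrt\pi\,\Gamma(\sigma)}{\Gamma(\sigma+\frac12)}\sum|c_0|^{-1-2\sigma},
\end{equation}
where $c_0$ runs over the lower left entries of the nontrivial double cosets of the cusp group, normalized to have width one.

Put $U(\sigma)=S(\sigma)\diag(\varphi_1(\sigma),\varphi_2(\sigma))$, and consider the equation
\begin{equation}\label{eq.secular}
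\det\bigl(I-e^{-\sigma L}U(\sigma)\bigr)=0 .
\end{equation}
Its set of roots is invariant under $\sigma\mapsto-\sigma$. The poles of $U$ in $\Re\sigma\ge0$ are simple, and lie in $(0,\frac12]$ or at positive integers. Outside small disjoint discs of a fixed radius about them,
\begin{equation}\label{eq.Ubound}
\|U(\sigma)\|\le e^{C\Re\sigma},\qquad\Re\sigma\ge0 .
\end{equation}
For $\varphi_i$ this follows from the Phragm\'en--Lindel\"of principle, after removing the poles with a Blaschke product. For $S$ it follows from Stirling's formula: the two eigenvalues have bounded logarithmic derivatives for $0\le\Re\sigma\le\frac14$, and are bounded elsewhere outside the discs.

On the imaginary axis $U$ is unitary, so its eigenvalues are $e^{h_\pm(\sigma)}$ with $h_\pm$ analytic and imaginary there. By \eqref{eq.Ubound}, $h_\pm'\le C$ on the axis. For real $L>C$, each equation
\begin{equation}\label{eq.root}
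\sigma L=h_\pm(\sigma)+2\pi ij,\qquad j\in\Z,
\end{equation}
therefore has exactly one imaginary solution. It tends to $0$ as $L\to\infty$, and is holomorphic at $L=\infty$. We call the solutions with $\Im\sigma>0$ \emph{threshold roots}.

\begin{lemma}\label{lem.threshold}
Suppose that $\frac14$ is not an eigenvalue of $Y_0$. If $\lambda_j(X_\ell)>\frac14$ tends to $\frac14$, then
\[
\lambda_j(X_\ell)=\tfrac14-\sigma(L)^2+O(\ell)
\]
for some threshold root $\sigma$. Different indices $j$ give different roots.
\end{lemma}

\begin{proof}
By symmetry and (A2), the cokernel of $A^i(0,\frac14)$ consists of cusp forms, so it is zero. For $\lambda$ near $\frac14$, the kernel of $A^i(0,\lambda)$ is thus spanned by a holomorphic vector $e^i(\lambda)$, with $z^i(e^i)\ne0$. For $\lambda\ne\frac14$ this vector is a multiple of the restricted Eisenstein series. By (A1) and Lemma \ref{lem.field}(1), an eigenfunction with $\|w\|=1$ has components
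\[
w^i=t_ie^i(\lambda)+O(\ell^2).
\]

For bounded $\lambda\ge\frac14$, the fundamental matrix of \eqref{eq.liouville} and its $\lambda$-derivative are $O(L^C)$. Hence $|t_1|\ge L^{-C}$. Consider two eigenfunctions, with eigenvalues $\lambda,\lambda'\geq\frac14$ near $\frac14$, rescaled so that $t_1=1$. Then their restrictions to $K^1$, their zero modes in the collar, and their restrictions to $K^2$ differ, in turn, by $O(L^C(|\lambda-\lambda'|+\ell^2))$. So do their nonzero modes in the collar, where the Dirichlet problem is coercive. If the eigenfunctions are orthogonal, we conclude that
\begin{equation}\label{eq.gap}
|\lambda-\lambda'|\ge L^{-C}.
\end{equation}

Next we exclude $\frac14\le\lambda\le\frac14+\ell$. At $\lambda=\frac14$, a zero mode is $|a|^{-1/2}(p_i\log|a|+q_i)$ near $\partial K^i$, up to relative error $O(\ell^2)$. Letting $\sigma\to0$ in \eqref{eq.neck} gives $q=(\frac12L+B_0)p$ for a constant matrix $B_0$. The line spanned by $z^i(e^i(\frac14))$ has an equation $p_i=0$ or $q_i=\rho_ip_i$. For large $L$ these four linear equations have an inverse of size $O(L^C)$. An eigenfunction in the range considered would satisfy them up to $O(\ell L^C)$, which is impossible.

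Thus $\sigma$ is imaginary with $|\sigma|\ge\ell^{1/2}$. The Wronskian of $\psi_\pm$ is comparable to $\sigma$, so the coefficients in \eqref{eq.neck} satisfy $q_i=\varphi_ip_i+O(\ell)$ and $|p|\ge c$. The unitary matrix $e^{-\sigma L}U(\sigma)$ therefore has an eigenvalue $1+O(\ell)$, and $\pm\sigma$ is within $O(\ell)$ of a threshold root. The off-diagonal entries of $U$ have modulus at least $c|\sigma|$, so distinct threshold roots near $0$ are at least $cL^{-2}$ apart. By continuity, the same root serves for all small $\ell$. The last assertion follows from \eqref{eq.gap}.
\end{proof}

In \eqref{eq.secular} we may now let $L$ be complex. We will use the \emph{Iversen property} of implicit functions, due to Julia and Sto\"{\i}low \cite{Ju,St}: if a holomorphic germ $\sigma(L)$ satisfies a nontrivial entire equation on $\C^2$, then any path from its base point can be uniformly approximated by paths, with the same initial point, along which the germ continues analytically. Applying this successively, we may continue finitely many germs along one path. Equation \eqref{eq.secular} becomes entire when its poles in $\sigma$ are cleared.

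\begin{proposition}\label{prop.monodromy}
Suppose that $\varphi_1(n)\ne\varphi_2(n)$ for all integers $n\ge1$. Then the squares of the threshold roots are algebraically independent over $\C$ as functions of $L$.
\end{proposition}

\begin{proof}
We first describe the roots near a pole $\beta>0$ of $U$. The two eigenvalues of the residue have different moduli. Indeed, at an integer $n$ the residue is a multiple of $\diag(\varphi_1(n),\varphi_2(n))$, and these numbers are positive by \eqref{eq.dirichlet}. At $\beta\le\frac12$ it is $S(\beta)\diag(r_1,r_2)$, with $r_i\ge0$ not both zero; this matrix has negative trace, nonnegative determinant and positive discriminant. So the eigenvalues of $U$ are meromorphic at $\beta$. For one with residue $r\ne0$, the corresponding equation for $\zeta=(\sigma-\beta)L$ is
\begin{equation}\label{eq.lambert}
\zeta e^\zeta=Le^{-\beta L}\bigl(r+O(\zeta/L)\bigr).
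\end{equation}
By Rouch\'e's theorem, this has a unique solution with $|\zeta|<1$ when $|L|$ is large and $|rLe^{-\beta L}|$ stays below a constant less than $1/e$. The solution is holomorphic in $L$ there. We call it the \emph{pole root} of type $(\beta,r)$.

By \eqref{eq.Ubound}, for real $L>C$ a root with $\Re\sigma>0$ lies in one of the small discs. It remains there as $L$ increases, and tends exponentially to the center. Thus any nonconstant root, continued to $L=+\infty$ along the real axis with small detours, becomes a threshold root or a pole root, up to sign.

Suppose now that $Q(\sigma_1^2,\dots,\sigma_\nu^2)=0$ for distinct threshold roots, with $Q\ne0$ and $\nu$ minimal. Regard \eqref{eq.root} for $\sigma_1$ as defining $L$ in terms of $\sigma$. Move $\sigma$ toward the pole $1$, avoiding singular and critical points, and approach it radially. Both eigenvalues of $U$ have a pole at $1$, so $L\to+\infty$ in a horizontal strip. This continues $\sigma_1$ to a pole root. Extend the path in $L$ so that it crosses the real axis far to the right. By the Iversen property, we may perturb the path so that all the $\sigma_j$ continue along it. From the crossing point, follow the real axis to $+\infty$. We obtain the relation $Q=0$ between the squares of $\nu$ distinct threshold roots and pole roots, at least one of which is a pole root.

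Among these pole roots, single out the one with the smallest $\beta$, and with the larger $|r|$ in case of a tie. Put
\[
L=iH+\beta^{-1}(\log H+s),\qquad \beta H\in2\pi\Z,\quad H\to+\infty .
\]
Then \eqref{eq.lambert} tends, locally uniformly, to
\begin{equation}\label{eq.model}
\zeta e^\zeta=ire^{-s}.
\end{equation}
Let $\Pi$ be the half-plane $|re^{-s}|<\rho$, where $\rho$ is slightly larger than $1/e$. On any bounded convex subset of $\Pi$, the other $\nu-1$ roots are single-valued and holomorphic for large $H$. For threshold roots this holds because $|L|$ is large, and for pole roots it holds by our choice of $(\beta,r)$. All $\nu$ roots can be continued from large real $L$ to the part of $\Pi$ where $\Re s$ is large.

Since $\rho>1/e$, the set $\{0<|\zeta e^\zeta|<\rho\}$ is connected, and it contains a loop around $0$. Hence the curve \eqref{eq.model} over $\Pi$ is connected. It has infinitely many sheets. We can therefore choose finitely many loops in $\Pi$ along which the small solution of \eqref{eq.model} continues to more than $\deg Q$ distinct branches. By the implicit function theorem, the same is true of the root we singled out, once $H$ is large. The other roots are unchanged along these loops.

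As a polynomial in the corresponding variable, $Q$ thus has more roots than its degree, so all its coefficients vanish at the other $\nu-1$ roots. Continuing back along the path, we obtain a nontrivial relation between $\nu-1$ threshold roots. This contradicts the minimality of $\nu$.
\end{proof}

\section{Generic Simplicity and Algebraic Independence}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{thm.simple}]
We use induction on $g$. Choose $\gamma$ so that its two sides have genus $g-1$ and $1$. There is a pair of hyperbolic cone surfaces of these genera, with a common angle $\alpha_0<\pi$, whose disjoint union has $m\le1$. For $g=2$ this is Lemma \ref{lem.open}(2). For $g\ge3$, take a surface from Lemma \ref{lem.open}(1), which applies by the inductive hypothesis, and one of the tori from Lemma \ref{lem.open}(2).

Realize this pair as $Y_{\alpha_0}$ for a pinching family $X_\ell$. By Lemma \ref{lem.generic}, $m(Y_\alpha)\le1$ for all but countably many $\alpha$. By Theorem \ref{thm.transfer}, no two branches of $X_\ell$ coincide identically. So $X_\ell$ has simple spectrum for all but countably many $\ell$. Lemma \ref{lem.generic}, applied to $\mathcal T_g$, completes the proof.
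\end{proof}

For Theorem \ref{thm.indep} we need two results on small eigenvalues. First, a hyperbolic surface of finite area and Euler characteristic $\chi$ has at most $-\chi$ eigenvalues in $[0,\frac14]$ \cite{OR,BMM}. Second, for $X\in\mathcal T_g$ and $1\le j\le2g-3$, the eigenvalue $\lambda_j(X)$ is comparable to the least total length of disjoint simple closed geodesics which cut $X$ into $j+1$ pieces, with constants depending only on $g$ \cite{SWY}.

\begin{proof}[Proof of Theorem \ref{thm.indep}]
Fix a nonzero rational polynomial $Q$, which we may assume is not divisible by any of its variables. There are countably many such polynomials. By Lemma \ref{lem.generic}, it is therefore enough to find one surface on which $Q$ vanishes at no tuple of eigenvalues with distinct positive indices.

Choose $\gamma$ so that its sides have genus $2$ and $g-2\ge2$, in this order. For generic values of the other Fenchel--Nielsen coordinates, the hypothesis of Proposition \ref{prop.descend} holds. Indeed, Theorem \ref{thm.simple} and Lemma \ref{lem.open}(1) give one surface with $m(Y_{\alpha_0})=0$, and we apply Lemma \ref{lem.generic}, first in the coordinates and then in $\alpha$.

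The hypothesis of Proposition \ref{prop.monodromy} is generic as well. Since $\frac14-n^2<0$, analytic perturbation theory shows that $\varphi_1(n)$ is an analytic function of $Y_0^1$. So it suffices to show that it is not constant. When the two pants curves adjacent to the cusp shrink, their pair of pants tends to the thrice-punctured sphere, and the sum in \eqref{eq.dirichlet} contains a term tending to $4^{-1-2n}$. On the other hand, the modular surface has a cover of degree $18$ with genus $2$ and one cusp. To obtain it, map the two free generators of the commutator subgroup of $\mathrm{PSL}_2(\Z)$ to distinct transpositions in $S_3$. For this cover the sum is $18^{-2n}\zeta(2n)/\zeta(2n+1)<4^{-1-2n}$.

Now remove the pants curves one at a time, starting with $\gamma$. Let $\Gamma_j$ be the set removed when $j+1$ pieces first appear, and include any remaining curves in $\Gamma_{2g-3}$. For $2\le j\le2g-3$, give the curves in $\Gamma_j\setminus\Gamma_{j-1}$ lengths in $(\varepsilon_j,2\varepsilon_j)$, where
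\[
\varepsilon_j=\varepsilon^{N^{2g-3-j}},\qquad N>\deg Q+1 ,
\]
and $\varepsilon$ is small. Within this open set, choose coordinates with both generic properties above.

Let $\mu_j=\lim\lambda_j(X_\ell)$. By \cite{SWY} and the collar lemma, $\mu_1=0$, and $\mu_j$ is comparable to $\varepsilon_j$ for $2\le j\le2g-3$. Distinct monomials in $\mu_2,\dots,\mu_{2g-3}$ of degree at most $\deg Q$ have distinct orders in $\varepsilon$. So for small $\varepsilon$ we have:
\begin{enumerate}
\item[($*$)] substituting distinct members of $\mu_1,\dots,\mu_{2g-3}$ for some or all of the variables of $Q$ leaves a nonzero polynomial.
\end{enumerate}
Each component of $Y_0$ has one eigenvalue near $0$ for each of its pairs of pants, so by \cite{OR,BMM} it does not have the eigenvalue $\frac14$. Likewise $\lambda_j(X_\ell)>\frac14$ for $j\ge2g-2$.

Suppose that for every small $\ell$, $Q$ vanishes at a tuple of eigenvalues of $X_\ell$ with distinct positive indices. Then it vanishes identically on some tuple of branches. By Proposition \ref{prop.descend}, these branches eventually have fixed indices. Those with $j\le2g-3$ equal $\mu_j+O(\ell^c)$. The others tend to $\frac14$, and by Lemma \ref{lem.threshold} they equal $\frac14-\sigma(L)^2+O(\ell)$ for distinct threshold roots $\sigma$.

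Substituting these leading terms in $Q$ gives a function which is holomorphic at $L=\infty$ and is $O(e^{-cL})$ as $L\to+\infty$. It therefore vanishes identically. This contradicts ($*$) and Proposition \ref{prop.monodromy}.
\end{proof}

\end{document}
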